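# Tightness of the recentered maximum of the characteristic polynomial of β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider β-ensembles on the real line, with $\beta\ge1$ and a regular one-cut polynomial potential. We prove that the maximum of the centered logarithm of the characteristic polynomial over a bulk interval is $\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$ up to a tight error, and we obtain the corresponding result for the eigenvalue counting function. We then include the spectral edges. For the GUE, this confirms the prediction of Fyodorov and Simm up to terms of order one.

## 1 Introduction

### Main result

Let $(\lambda_1,\dots,\lambda_N)\in\mathbb R^N$ have density proportional to
$$\prod_{j<k}|\lambda_j-\lambda_k|^\beta\exp\Big(-\frac{\beta N}2\sum_jV(\lambda_j)\Big),\tag{1.1}$$
where $\beta\ge1$ and $V$ is a real polynomial of even degree with positive leading coefficient. Suppose that the equilibrium measure $\mu$ has density
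$$\rho(x)=\tfrac1\pi\, r(x)\sqrt{(x-a_-)(a_+-x)},\qquad x\in[a_-,a_+],$$
where the polynomial $r$ has no real zeros. This holds whenever $V''>0$. The GOE, GUE and GSE correspond to $V(x)=x^2/2$ and $\beta=1,2,4$.

For $\operatorname{Im}z>0$, set
$$L(z)=\sum_j\log(z-\lambda_j)-N\int\log(z-x)\,\mu(dx),$$
with the principal branch. Extend $L$ by continuity to real points that are not eigenvalues; suprema over real intervals are taken over such points. Then $\operatorname{Re}L$ is the centered logarithm of the modulus of the characteristic polynomial, and
$$\operatorname{Im}L(x)=\pi\big(\#\{j:\lambda_j>x\}-N\mu(x,\infty)\big).$$
Put $m_N=\sqrt{2/\beta}\,\big(\log N-\frac34\log\log N\big)$ and $\beta_*=38+12\sqrt{10}\approx75.9$.

**Theorem 1.1.** *Let $I\subset[a_-,a_+]$ be a closed interval of positive length, and let $F$ be one of $\operatorname{Re}L$, $\operatorname{Im}L$, $-\operatorname{Im}L$. If $F=\operatorname{Re}L$ and $I$ contains $a_-$ or $a_+$, assume that $\beta<\beta_*$. Then the sequence*
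$$\sup_{x\in I}F(x)-m_N,\qquad N\ge2,$$
*is tight.*

In particular, if $H_N$ is a GUE matrix and $O_{\mathbb P}(1)$ denotes a tight sequence, then
$$\max_{|x|\le2}\Big(\log|\det(x-H_N)|-N\big(\tfrac{x^2}4-\tfrac12\big)\Big)=\log N-\tfrac34\log\log N+O_{\mathbb P}(1).$$
For every $\beta\ge1$ and every $V$ as above, we also obtain the rigidity estimate
$$\sup_{x\in\mathbb R}\big|\#\{j:\lambda_j\le x\}-N\mu(-\infty,x]\big|=m_N/\pi+O_{\mathbb P}(1).$$
The threshold $\beta_*$ appears because, at height $N^{-2/3}$ above an edge, $\operatorname{Re}L$ is about $(\frac16-\frac1{3\beta})\log N$ (Lemma 3.1). This exceeds $m_N$ when $\beta>\beta_*$. We do not prove convergence in law.

The proof rests on an idea that Acosta [1] used for Gaussian fields. One compares with the modified branching random walk (MBRW) by Slepian's Lemma. A sparse set is unlikely to contain a high point of the MBRW, so an independent local field with light tails changes the maximum by only $O(1)$.

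To apply this, we view (1.1) as the final state of a stationary Dyson Brownian motion and build an exactly Gaussian log-correlated field from its driving noise. The difference between $L$ and this field is not independent of it. However, the difference can be large only if some recent martingale increment is exceptional, and this has superexponentially small probability *conditionally on the past*. Such a conditional bound can replace independence.

Section 2.1 defines the fields, and Sections 2.2 and 2.3 bound the two tails in a window of the spectrum. Section 3 combines the windows. The estimates on the dynamics are proved in the Appendix.

The constants $c,C>0$ may change between occurrences and depend only on $\beta$, $V$ and $I$, unless a subscript such as $q$ indicates more. Numbered constants are fixed. We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm, and $A\asymp B$ if $cB\le A\le CB$. Throughout, $F=\operatorname{Re}(\alpha L)$ with $\alpha\in\{1,i,-i\}$.

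### Related work

Fyodorov, Hiary and Keating [2] predicted the behavior of the maximum for random unitary matrices. For the circular β-ensemble, Chhaibi, Madaule and Najnudel [3] proved tightness, and Paquette and Zeitouni [4] proved convergence in law. Both proofs use the independent Verblunsky coefficients of that model.

The conjecture for the GUE is due to Fyodorov and Simm [5]. For $\beta=2$, the leading order was found by Lambert and Paquette [6] for $\operatorname{Re}L$, and by Claeys, Fahs, Lambert and Webb [7] for $\operatorname{Im}L$. Bourgade, Lopatto and Zeitouni [8] obtained the leading order for general β-ensembles and for Wigner matrices. The closest result we know is that of Augeri and Zeitouni [9]. They found the $\log\log N$ term of $\operatorname{Re}L$ in the bulk for random Jacobi matrices, which include the Gaussian β-ensembles. For $\beta\ge1$, Theorem 1.1 reduces the error to order one. It also covers general potentials, the counting function and the edges.

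The MBRW was introduced by Bramson and Zeitouni [10]. The estimate on its maximum over a subset, which we take from [1], goes back to Bramson, Ding and Zeitouni [11]. Following Dyson Brownian motion along characteristics is an established technique; see Huang and Landon [12] and Bourgade [13]. Dynamics were applied to maxima in [8] and by Cipolloni and Landon [14]. The integration by parts in Section 3.1 is in the spirit of [15] and [16].

## 2 Comparison to the MBRW

### 2.1 Auxiliary fields

This subsection introduces the fields and lists their properties. Lemma 2.1 and Propositions 2.2 and 2.3 are proved in the Appendix.

#### Known estimates

Let $s(z)=\int(x-z)^{-1}\mu(dx)$ and $b=s+V'/2$. Let $f_z(x)=(V'(x)-V'(z))/(x-z)$ and
$$Q(z)=\sum_jf_z(\lambda_j)-N\int f_z\,d\mu .$$
We recall the classical identity
$$s(z)^2+V'(z)s(z)+\int f_z\,d\mu=0.\tag{2.1}$$
Moreover, $b(z)=r(z)\sqrt{(z-a_-)(z-a_+)}$, with boundary value $i\pi\rho$ on the support.

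We use two published estimates. By the local law of Bourgade, Mody and Pain [17, Theorem 1.1], there is $\eta_0\in(0,1)$ such that, for all $q\ge1$,
$$\|L'(x+i\eta)\|_q\le C_q/\eta\qquad\text{if }0<\eta\le\eta_0,\quad a_--\eta\le x\le a_++\eta.\tag{2.2}$$
Johansson [15, Theorem 2.4] proved that $\mathbb E\exp(\sum_jh(\lambda_j)-N\int h\,d\mu)$ has a finite limit whenever $h$ is smooth, $|h|\le C(1+|V|)$, and $h'$ has polynomial growth. Consequently, for each fixed $z$ with $\operatorname{Im}z>0$ and each compact $K\subset\mathbb C$,
$$\|L(z)\|_q\le C_{q,z},\qquad\big\|\sup\nolimits_K|Q|\big\|_q\le C_{q,K}.\tag{2.3}$$

#### Windows

Fix a small constant $c_0$. Given $x_0\in(a_-,a_+)$ at distance $d$ from the nearer edge, set
$$\kappa=c_0d,\qquad n=N\kappa\sqrt d .$$
The *window at $x_0$* is obtained by the change of variable $x\mapsto(x-x_0)/\kappa$. We replace $V$ by $\frac NnV(x_0+\kappa\,\cdot)$, and $\mu$ by $\frac Nn$ times its image.

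In the rest of Section 2 and in the Appendix, all letters refer to the rescaled objects, and $n$ exceeds a large constant. There are still $N$ particles, but the coefficient $N$ in (1.1), $L$ and $Q$ becomes $n$. Identity (2.1) is unchanged.

The new $L$, $b$ and $Q$ are the old ones evaluated at $x_0+\kappa z$ and multiplied by $1$, $d^{-1/2}$ and $\kappa d^{-1/2}$, respectively. If $c_0$ is small, $b$ and $s$ continue analytically from the upper half-plane to $|z|\le4$, and
$$c\le\operatorname{Im}b\le|b|\le C,\qquad|\operatorname{Im}s|+|b'|+|s'|+|s''|\le C\qquad(|z|\le3).\tag{2.4}$$
Also, on $|z|\le4$,
$$\|L'(z)\|_q\le C_q/\operatorname{Im}z\quad(\operatorname{Im}z>0),\qquad\big\|\sup|Q|\big\|_q\le C_q .\tag{2.5}$$
All these constants are uniform in $x_0$. The following deterministic bound lets us reach the real axis.

**Lemma 2.1.** *Let $|z|,|z'|\le2$, $\eta=\operatorname{Im}z>0$, $\operatorname{Im}z'\ge0$ and $|z'-z|\le K\eta$. Then*
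$$F(z')\le F(z)+C_K\big(\eta|L'(z)|+n\eta\big).$$

#### Dyson Brownian motion

Fix a constant $T>0$ with $T\sup_{|z|\le3}|b|\le1/8$. On $[-T,0]$, consider the stationary solution of
$$d\lambda_j=\sqrt{\frac2{\beta n}}\,dB_j+\Big(\frac1n\sum_{k\ne j}\frac1{\lambda_j-\lambda_k}-\frac12V'(\lambda_j)\Big)dt .$$
For $\beta\ge1$ this equation has a unique non-colliding strong solution [18], and the rescaled law (1.1) is reversible for it. A subscript $t$ indicates evaluation at time $t$, and we identify $L$ with $L_0$. The function $s_t(z)=\frac1n\sum_j(\lambda_j(t)-z)^{-1}$ satisfies
$$s_t=s-\frac{L_t'}n,\qquad\frac1n\sum_j\frac1{|\lambda_j(t)-z|^2}=\frac{\operatorname{Im}s_t(z)}{\operatorname{Im}z}.\tag{2.6}$$
Symmetrization gives $\sum_{j\ne k}[(z-\lambda_j)(\lambda_j-\lambda_k)]^{-1}=\frac12(n^2s_t^2-ns_t')$. Itô's formula and (2.1) then yield
$$dL_t(z)=\sqrt{\frac2{\beta n}}\sum_j\frac{dB_j}{\lambda_j-z}+\Big(bL_t'-\frac{(L_t')^2}{2n}+\Big(\frac12-\frac1\beta\Big)s_t'-\frac{Q_t}2\Big)(z)\,dt.\tag{2.7}$$

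Let $\phi_\tau$ be the flow $\partial_\tau\phi_\tau=b(\phi_\tau)$, with $\phi_0(z)=z$. By (2.4), $\operatorname{Im}\phi_\tau$ increases at a rate of order one. Along a *characteristic* $z_t=\phi_{t^*-t}(z^*)$ we have $\dot z_t=-b(z_t)$, so the term $bL_t'$ disappears from $dL_t(z_t)$.

#### The Gaussian field

For an integer $w\ge2$, *layer $w$* is the set of $t\in[-T,0]$ with $(w-1)^{20}\le n|t|<w^{20}$. During a nonempty layer $w$, divide $[-1,1]$ into *blocks* $\Delta$ of equal length between $w^{10}/n$ and $2w^{10}/n$. Let $x_\Delta$ be the midpoint of $\Delta$, and let $N_\Delta(t)$ be the number of particles in it. Define
$$dW_\Delta=N_\Delta^{-1/2}\sum_{j:\lambda_j\in\Delta}dB_j$$
when $N_\Delta>0$, and use an auxiliary independent Brownian motion when $N_\Delta=0$.

Let $(\mathcal F_t)$ be generated by the initial configuration and all these Brownian motions. By Lévy's characterization, the $W_\Delta$ are independent $(\mathcal F_t)$-Brownian motions. For $x\in\mathcal X:=n^{-1}\mathbb Z\cap[-\frac14,\frac14]$, set
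$$G_t(x)=\sqrt{\frac2\beta}\int_{-T}^{t\wedge(-1/n)}\sum_\Delta\frac{\sqrt{\mu(\Delta)}}{x_\Delta-\phi_{|\tau|}(x)}\,dW_\Delta(\tau),$$
and let $g_t=\operatorname{Re}(\alpha G_t)$ and $g=g_0$. The integrands are deterministic. Hence $g$ is a centered Gaussian field, and $g-g_t$ is independent of $\mathcal F_t$.

**Proposition 2.2.** *There is a constant $C_0$ such that, for all $x,x'\in\mathcal X$,*
$$\big|\beta\operatorname{Cov}(g(x),g(x'))+\log\max\{1/n,|x-x'|\}\big|\le C_0 .$$

The next proposition describes the difference between $F$ and $g$. Write $t_w=-w^{30}/n$.

**Proposition 2.3.** *There are constants $w_0,C_1$, an event $\Omega$, a random variable $\Lambda\ge0$, and events "$x$ is $w$-quiet", for $x\in\mathcal X$ and integers $w\ge w_0$, with the following properties.*

*(a) We have $\|\Lambda\|_2\le C$ and $\mathbb P(\Omega^c)\le C/n$. On $\Omega$, $|L'(z)|\le n^{1/100}/\operatorname{Im}z$ whenever $|z|\le2$ and $\operatorname{Im}z\ge1/n$.*

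*(b) We have $\mathbb P(x\text{ is not }w\text{-quiet})\le\exp(-w^{3/2})$. If $w\le2\log n$, the same bound holds conditionally on $\mathcal F_{t_w}$.*

*(c) Suppose that $\Omega$ occurs, $w_0\le w\le2\log n$, and $x$ is $v$-quiet for all $v\ge w$. Then $|g(x)-g_{t_w}(x)|\le w$, and*
$$F(x')-F(i)\le g(x)+C_1(w^{1.1}+\Lambda)\qquad\text{for real }x'\text{ with }|x'-x|\le1/n.\tag{2.8}$$
*Moreover, there is a point $z$ with $\operatorname{Im}z>0$ and $|z-x|\le Cw^{1.1}/n$ such that*
$$F(z)-F(i)\ge g(x)-C_1(w^{1.1}+\Lambda).\tag{2.9}$$

#### Modified branching random walk

For small dyadic $\epsilon$, the one-dimensional MBRW is a centered Gaussian field $(\xi^v:v\in\epsilon\mathbb Z\cap[0,1))$. Its variance is $\log(1/\epsilon)$, and for $v\ne v'$,
$$-\log|v-v'|-C\le\operatorname{Cov}(\xi^v,\xi^{v'})\le-\log|v-v'| .$$
For every subset $A$ of the index set, every $y\in\mathbb R$ and every $u\ge0$,
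$$\mathbb P\Big(\max_{v\in A}\xi^v\ge\sqrt\beta\,m_{1/\epsilon}+y\Big)\le C(\epsilon|A|)^{1/2}e^{-cy},\tag{2.10}$$
$$\mathbb P\Big(\max_v\xi^v\le\sqrt\beta\,m_{1/\epsilon}-u\Big)\le Ce^{-cu}.\tag{2.11}$$
These facts are Propositions 4.1, 4.3 and 2.6 of [1].

### 2.2 The right tail

We first transfer (2.10) to $g$.

**Proposition 2.4.** *For all $S\subset\mathcal X$ and $u\ge0$,*
$$\mathbb P\big(\max_{\mathcal X}g\ge m_n+u\big)\le Ce^{-cu},\qquad\mathbb P\big(\max_Sg\ge m_n-u\big)\le C(|S|/n)^{1/2}e^{Cu}.$$

*Proof.* Let $K$ be the largest power of two with $K\le ne^{-C_0}$. Let $1/\epsilon$ be the smallest power of two with $1/\epsilon\ge ne^{C_0}$. Split $\mathcal X$ into a bounded number of runs of at most $K$ consecutive points. It suffices to treat subsets of a single run.

Number the points of the run by $0\le j<K$, and associate the $j$-th point with $\xi^{j/K}$. By Proposition 2.2, the field $\sqrt\beta g$ has smaller variances and larger off-diagonal covariances than $(\xi^{j/K})_j$.

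Add independent centered Gaussian variables to the values of $\sqrt\beta g$ so that the variances agree. The variable added at the maximizer of $g$ on $S$ is nonnegative with conditional probability at least $1/2$. Slepian's Lemma therefore gives, for every $h$,
$$\mathbb P\big(\max_S\sqrt\beta g\ge h\big)\le2\,\mathbb P\big(\max_{v\in A}\xi^v\ge h\big),$$
where $A$ is the image of $S$. Since $m_{1/\epsilon}=m_n+O(1)$, both claims follow from (2.10). ∎

The next lemma replaces the independence used in [1, Proposition 2.3]. It assumes nothing about the joint law of the events $A_x$.

**Lemma 2.5.** *Let $t\in[-T,0]$ and $p\in[0,1]$. Suppose that $\mathbb P(A_x\mid\mathcal F_t)\le p$ for every $x\in\mathcal X$. Then, for $u\ge0$,*
$$\mathbb P\big(\text{for some }x,\ A_x\text{ occurs and }g_t(x)\ge m_n-u\big)\le Cp^{1/2}e^{Cu}.$$

*Proof.* The set $H=\{x:g_t(x)\ge m_n-u\}$ is $\mathcal F_t$-measurable. A conditional union bound shows that the probability is at most $\mathbb E\min\{1,p|H|\}$.

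Let $\Gamma$ contain each point of $\mathcal X$ with probability $p$, independently of each other and of everything else. Since $\min\{1,pk\}\le2(1-(1-p)^k)$,
$$\mathbb E\min\{1,p|H|\}\le2\,\mathbb P\big(\max_\Gamma g_t\ge m_n-u\big)\le4\,\mathbb P\big(\max_\Gamma g\ge m_n-u\big).$$
The second inequality holds because $g-g_t$ is centered Gaussian and independent of $(g_t,\Gamma)$. Now condition on $\Gamma$, apply Proposition 2.4, and use $\mathbb E(|\Gamma|/n)^{1/2}\le p^{1/2}$. ∎

For an integer $w\in[w_0,\log n]$, let $E_w$ be the event that there exist $x\in\mathcal X$ and $v\ge w$ such that $x$ is not $v$-quiet and
$$v>\log n\qquad\text{or}\qquad g_{t_{v+1}}(x)\ge m_n-(C_1+2)(v+1)^{1.1}.$$
Proposition 2.3(b) and Lemma 2.5 give
$$\mathbb P(E_w)\le n\sum_{v>\log n}e^{-v^{3/2}}+C\sum_{v\ge w}e^{-v^{3/2}/2+Cv^{1.1}}\le\frac Cn+Ce^{-w}.\tag{2.12}$$

On $\Omega\setminus E_w$, let $w(x)$ be the least integer $w'\ge w$ such that $x$ is $v$-quiet for all $v\ge w'$. Then $w(x)\le\log n+1$, so Proposition 2.3(c) applies with $w(x)$. If $w(x)>w$, then $x$ is not $(w(x)-1)$-quiet. Thus, on $\Omega\setminus E_w$, every $x\in\mathcal X$ satisfies
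$$w(x)=w\qquad\text{or}\qquad g(x)<m_n-(C_1+1)\,w(x)^{1.1}.\tag{2.13}$$

Write $F^*=\sup_{x\in[-1/4,1/4]}F(x)-F(i)$.

**Proposition 2.6.** *For all $u\ge1$, $\ \mathbb P(F^*\ge m_n+u)\le C(u^{-2}+n^{-1})$.*

*Proof.* We may assume that $u$ is large. Take $w=\lfloor\min\{\sqrt u,\log n\}\rfloor$. On $\Omega\setminus E_w$, (2.8) and (2.13) imply
$$F^*\le\max\big\{m_n,\ \max_{\mathcal X}g+C_1w^{1.1}\big\}+C_1\Lambda .$$
This is less than $m_n+u$ unless $\max g\ge m_n+u/2$ or $C_1\Lambda\ge u/4$. Apply Propositions 2.3(a) and 2.4, together with (2.12). ∎

### 2.3 The left tail

Let $\mathcal X'=\mathcal X\cap[0,1/8]$.

**Proposition 2.7.** *For all $u\ge0$, $\ \mathbb P(\max_{\mathcal X'}g\le m_n-u)\le Ce^{-cu}$.*

*Proof.* Let $P$ be a large integer, and let $K$ be the largest power of two with $PK\le n/8$. We compare $Y_j=\sqrt\beta\,g(jP/n)$, $0\le j<K$, with the MBRW for $\epsilon=1/K$. For $j\ne k$,
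$$\operatorname{Cov}(Y_j,Y_k)\le\log\frac{16K}{|j-k|}+C_0\le\operatorname{Cov}(\xi^{j/K},\xi^{k/K})+C',$$
where $C'$ does not depend on $P$. Fix $P$ so that $\operatorname{Var}Y_j\ge\log K+C'$ for all $j$.

Add to the MBRW one common independent centered Gaussian variable of variance $C'$. Then add independent ones at each point, so that the variances match those of $Y$. By Slepian's Lemma, $\max_j Y_j$ stochastically dominates the maximum of the resulting field. Evaluate that field at the maximizer of $\xi$. The added variables have bounded variances, so (2.11) gives the claim. ∎

**Proposition 2.8.** *For $1\le u\le m_n/2$, $\ \mathbb P(F^*\le m_n-u)\le C(u^{-2}+n^{-1})$.*

*Proof.* Assume that $u$ is large, and take $w=\lfloor\sqrt u\rfloor$. Outside an event of probability $C(u^{-2}+n^{-1})$, the event $\Omega\setminus E_w$ occurs, $C_1\Lambda\le u/4$, and some $x\in\mathcal X'$ has $g(x)\ge m_n-w$. By (2.13), $w(x)=w$. Hence (2.9) provides a point $z$ within distance $Cw^{1.1}/n$ of $x$ such that
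$$F(z)-F(i)\ge m_n-u/2 .$$

The function $F-F(i)$ is harmonic and bounded above in the upper half-disc of radius $1/4$. It is continuous up to the boundary, except at finitely many points. On the circular arc it is at most $Cn^{1/100}\log n$. To see this, integrate the bound of Proposition 2.3(a) down to height $1/n$, and use Lemma 2.1 below that height.

Seen from $z$, the arc has harmonic measure at most $Cw^{1.1}/n$. Therefore $F(z)-F(i)\le\max\{F^*,0\}+1$, and so $F^*>m_n-u$. ∎

## 3 From windows to the whole spectrum

We return to the original coordinates and treat the edge $a=a_+$. The other edge is handled by reflection. Fix a small $d_0\le\eta_0/2$ such that $|b(a+iy)|\asymp\sqrt y$ for $0<y\le d_0$.

### 3.1 The field above an edge

Set $\chi=(\frac14-\frac1{2\beta})\operatorname{Re}\alpha$.

**Lemma 3.1.** *For $N^{-2/3}\le d\le d_0$,*
$$\big\|F(a+id)-\chi\log(1/d)\big\|_4\le C\sqrt{\log(1/d)}.$$

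*Proof.* Let $\mathcal L$ be the generator of Dyson Brownian motion in the original coordinates. Then $\mathcal L[L(z)]$ is the drift in (2.7), with $N$ in place of $n$. Solving for $L'$ gives
$$L'=\frac{\mathcal LL}b-\Big(\frac12-\frac1\beta\Big)\frac{s'}b+\frac1b\Big[\frac{(L')^2}{2N}+\Big(\frac12-\frac1\beta\Big)\frac{L''}N+\frac Q2\Big].$$
At $z=a+iy$ we have $s'/b=(2iy)^{-1}+O(y^{-1/2})$. By (2.2), Cauchy's estimate and (2.3), the last term has $L^4$ norm at most $C(N^{-1}y^{-5/2}+y^{-1/2})$. The integral of this bound over $[d,d_0]$ is $O(1)$.

Now use $L(a+id)=L(a+id_0)-i\int_d^{d_0}L'(a+iy)\,dy$ and (2.3). The variable $Y=F(a+id)-\chi\log(1/d)$ can be written as $Y=\mathcal L\Psi+R$, where $\|R\|_4\le C$ and
$$\Psi=\operatorname{Re}\Big(-i\alpha\int_d^{d_0}\frac{L(a+iy)}{b(a+iy)}\,dy\Big).$$
Integration by parts gives $\mathbb E[Y^3\mathcal L\Psi]=-3\,\mathbb E[Y^2\Theta]$, where $\Theta=(\beta N)^{-1}\sum_j\partial_jY\,\partial_j\Psi$. Direct differentiation shows that
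$$|\partial_jY|\le C(|\lambda_j-a|+d)^{-1},\qquad|\partial_j\Psi|\le C(|\lambda_j-a|+d)^{-1/2}.$$

For $y\in[d,d_0]$,
$$N^{-1}\#\{j:|\lambda_j-a|\le y\}\le2y\big(\operatorname{Im}s(a+iy)+|L'(a+iy)|/N\big),$$
and the right side has $L^2$ norm at most $Cy^{3/2}$. Summing over dyadic values of $y$ gives $\|\Theta\|_2\le C\log(1/d)$. The lemma follows from
$$\|Y\|_4^4\le3\|Y\|_4^2\|\Theta\|_2+\|Y\|_4^3\|R\|_4 .\qquad∎$$

### 3.2 Tightness

*Proof of Theorem 1.1.* For a fixed window we have $n\asymp N$, so $m_n=m_N+O(1)$. The reference value $F(x_0+i\kappa)$ is tight by (2.3). Propositions 2.6 and 2.8 therefore prove the theorem for the interval $[x_0-\kappa/4,x_0+\kappa/4]$.

If $c_0$ is small, $I$ contains such an interval, and this gives the lower bound in all cases. Finitely many such intervals cover any compact subset of $(a_-,a_+)$. It remains to prove the upper bound on $[a-d_0,a]$ when $a\in I$. In this case the hypothesis of the theorem is equivalent to
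$$\chi<\tfrac32\sqrt{2/\beta}.\tag{3.1}$$

Let $d_j=d_0(1-c_0/4)^j$, and consider the windows at $x_j=a-d_j$. Their parameters are $\kappa_j=c_0d_j$ and $n_j=c_0Nd_j^{3/2}$, and $x_{j+1}=x_j+\kappa_j/4$. Let $J$ be the last index with $n_J\ge\sqrt{\log N}$. The derivative of $m_n$ with respect to $\log n$ tends to $\sqrt{2/\beta}$ as $n\to\infty$. So (3.1) implies, for large $N$ and $j\le J$,
$$\chi\log(1/d_j)+m_{n_j}\le m_N-cj+C .$$
By (2.2), $\|F(x_j+i\kappa_j)-F(a+id_j)\|_4\le C$. Proposition 2.6 and Lemma 3.1 now give, for large $u$,
$$\mathbb P\Big(\sup_{[x_j,x_{j+1}]}F\ge m_N+u\Big)\le\frac C{(u+j)^2}+\frac C{n_j}+\frac{C(1+j)^2}{(u+j)^4}.$$
The sum over $j\le J$ is at most $C/u+C/\sqrt{\log N}$.

Finally, put $d=d_J$, so that $Nd^{3/2}\asymp\sqrt{\log N}$. Repeat the proof of Lemma 2.1, using $\operatorname{Im}s(a+id)\le C\sqrt d$ and $|s'(z)|\le C|z-a|^{-1/2}$ in place of (2.4). This gives
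$$\sup_{[a-d,a]}F\le F(a+id)+C\big(d\,|L'(a+id)|+Nd^{3/2}\big).$$
By Lemma 3.1 and (2.2), the right side divided by $\log N$ converges in probability to $2\chi/3$. By (3.1), it is less than $m_N$ with probability tending to one. ∎

## 4 Appendix

This section proves the statements of Section 2.1. We work in a window.

*Proof of Lemma 2.1.* Put $\zeta_j=(z'-z)/(z-\lambda_j)$, so that $|\zeta_j|\le K$, and let
$$R_j=\log(z'-\lambda_j)-\log(z-\lambda_j)-\zeta_j .$$
Then $\operatorname{Re}R_j=\log|1+\zeta_j|-\operatorname{Re}\zeta_j\le|\zeta_j|^2/2$. Also $|\operatorname{Im}R_j|\le C_K|\zeta_j|^2$. This follows from Taylor's formula if $|\zeta_j|\le1/2$, and from $|\operatorname{Im}R_j|\le\pi+K$ otherwise.

By (2.4) and (2.6), $\sum_j|\zeta_j|^2\le C_K(n\eta+\eta|L'(z)|)$. The deterministic part of $L$ has second derivative $O(n)$, so its Taylor remainder is at most $C_Kn\eta^2$. The linear terms add up to $(z'-z)L'(z)$. ∎

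*Proof of Proposition 2.2.* Write $z=\phi_\tau(x)$ and $z'=\phi_\tau(x')$. The covariance equals
$$\frac2\beta\int_{1/n}^T\sum_\Delta\mu(\Delta)\operatorname{Re}\frac\alpha{x_\Delta-z}\operatorname{Re}\frac\alpha{x_\Delta-z'}\,d\tau .$$
The blocks have length at most $C\sqrt{\tau/n}$. Replacing the sum by a $\mu$-integral over $[-1,1]$ therefore costs $Cn^{-1/2}\tau^{-3/2}$, whose integral in $\tau$ is bounded. Extending the $\mu$-integral to $\mathbb R$ costs at most $C\operatorname{Im}s(i)\le C$. The result is
$$\frac12\operatorname{Re}\frac{s(z)-\overline{s(z')}}{z-\overline{z'}}+\frac12\operatorname{Re}\Big(\alpha^2\,\frac{s(z)-s(z')}{z-z'}\Big).$$
The second term is bounded, by (2.4). With $\delta=\tau+|x-x'|$, we have $|z-\overline{z'}|\asymp\delta$ and
$$s(z)-\overline{s(z')}=2\pi i\rho(x)+O(\delta),\qquad z-\overline{z'}=x-x'+2\pi i\rho(x)\tau+O(\tau\delta).$$
Consequently,
$$\beta\operatorname{Cov}(g(x),g(x'))=\int_{1/n}^T\frac{(2\pi\rho(x))^2\tau\,d\tau}{(x-x')^2+(2\pi\rho(x)\tau)^2}+O(1).$$
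Since $\rho\asymp1$, this proves the proposition. ∎

The rest of the Appendix proves Proposition 2.3.

#### The global event

For $|x|\le1/2$, let
$$M_t^{\rm out}(x)=\sqrt{\frac2{\beta n}}\int_{-T}^t\sum_{j:|\lambda_j|>1}\frac{dB_j(\tau)}{\lambda_j-\phi_{|\tau|}(x)} .$$
With suprema over $x\in[-\frac14,\frac14]$ and $t\in[-T,0]$, define
$$\Lambda=\sup_x|L_{-T}(\phi_T(x))-L_0(i)|+\int_{-T}^0\sup_{|z|\le2}\big(|Q_t|+|Q_t'|\big)\,dt+\sup_{x,t}|M^{\rm out}_t(x)| .$$
Put $w_*=\lfloor n^{1/100}\rfloor$. Let $\Omega$ be the event that $\Lambda\le w_*$ and
$$|L_t'(z)|\le w_*/\operatorname{Im}z\qquad\text{for all }t\in[-T,0],\ |z|\le2,\ \operatorname{Im}z\ge1/n.\tag{4.1}$$

*Proof of Proposition 2.3(a).* We first show that $\|\Lambda\|_q\le C_q$ for every $q\ge2$. By stationarity, (2.5) holds at every time, and this bounds the second term of $\Lambda$.

For the first term, note that $\operatorname{Im}\phi_T(x)\ge c$. So (2.5) and Cauchy's formula bound $\sup_x|L_{-T}(\phi_T(x))-L_{-T}(i)|$ in $L^q$. The coefficients of (2.7) at $z=i$ are bounded in every $L^q$, and hence so is $L_{-T}(i)-L_0(i)$.

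In the third term, each kernel is analytic in the disc $|x|\le1/2$ and is bounded there by $C/|\lambda_j-i|$. Apply Cauchy's formula on $|x|=1/2$, the Burkholder–Davis–Gundy inequality, and (2.6) at $z=i$.

It remains to consider (4.1). In its domain, (2.5), (2.6) and the $z$-derivative of (2.7) give
$$\|L_t'(z)-L_{t'}'(z')\|_q\le C_qn^{10}\big(|t-t'|^{1/2}+|z-z'|\big).$$
By Kolmogorov's criterion, outside an event of probability $C/n$, the field varies by at most $1$ over space-time distances $n^{-100}$. On a net with this mesh, use (2.5) with $q$ large and a union bound. ∎

#### Regular and quiet points

For $x\in\mathcal X$ and an integer $w$, let
$$D(x,w)=\big\{(t,z):\ t\in[-T,0],\ |z|\le2,\ \ \max\{|t|,|z-x|\}\le w^{20}/n,\ \ \operatorname{Im}z\ge w^{1.1}/n\big\}.$$
Call $x$ *$w$-regular* if $|L_t'(z)|\le w/\operatorname{Im}z$ on $D(x,w)$. On $\Omega$, every $x$ is $w$-regular for all $w\ge w_*$.

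For $w<w_*$, fix a net of at most $Cw^{60}$ points of $D(x,w)$. Choose it so that each $(t,z)\in D(x,w)$ has a net point $(t^*,z^*)$ with $t\le t^*\le t+1/n$ and $|z-z^*|\le1/n$.

For a complex continuous martingale $M$ started at $0$, let $\langle M\rangle$ be the sum of the total quadratic variations of its real and imaginary parts. We say that $x$ is *$w$-quiet* if the implication
$$\langle M\rangle\le w^{0.2}\sigma^2\quad\Longrightarrow\quad\sup_t|M_t|\le w^{0.9}\sigma\tag{4.2}$$
holds for each of the following pairs $(M,\sigma)$. When $w\ge w_*$, only the first is required.

1. With $\sigma=w^{-3}$: the martingale on layer $w$ with differential
$$\sqrt{\frac2{\beta n}}\sum_{j:|\lambda_j|\le1}\frac{dB_j}{\lambda_j-\phi_{|t|}(x)}-dG_t(x).$$
2. With $\sigma=1/\operatorname{Im}z^*$, for each net point $(t^*,z^*)$: the martingale part of $L_t'(\phi_{t^*-t}(z^*))$ on $[t_w,t^*]$.
3. With $\sigma=1$: the martingale $G_t(x)-G_{t_w}(x)$ on $[t_w,0]$.
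4. With $\sigma=1$: the martingale part of $L_t(z^w_t)$ on $[-w^{20}/n,0]$. Here $z_t^w=\phi_{|t|\vee\tau_w}(x)$ and $\tau_w=C_2w^{1.1}/n$, where $C_2$ is chosen so that $\operatorname{Im}z_t^w\ge w^{1.1}/n$.

Quietness does not assert that any quadratic variation is small. For this reason its probability can be bounded whatever the past.

*Proof of Proposition 2.3(b).* By the exponential martingale inequality, each implication (4.2) fails with probability at most $4\exp(-w^{1.6}/4)$. This holds conditionally on the past at the starting time of $M$. For $w<w_*$, all the starting times are at least $t_w$. There are at most $Cw^{60}$ implications, so the claim follows if $w_0$ is large. ∎

The next lemma controls the nonlinear terms in (2.7) and in its derivative.

**Lemma 4.1.** *Let $|z|\le1$, $y=\operatorname{Im}z>0$ and $0<v\le ny$. If $|L_t'|\le v/y$ on the segment $[z,z+iy]$, then*
$$\operatorname{Im}s_t(z)\le C,\qquad|s_t''(z)|\le\frac C{y^2},\qquad\frac{|L_t''(z)|}n\le\frac Cy\sqrt{\frac v{ny}}.$$

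*Proof.* By (2.4) and (2.6), the first two bounds hold on the whole segment. Hence $|L_t'''|\le Cn/y^2$ there. Taylor's formula with step $h\le y$ gives $|L_t''(z)|\le2v/(yh)+Chn/y^2$. Take $h=y\sqrt{v/(ny)}$. ∎

**Lemma 4.2.** *Let $w\ge w_0$, with $w_0$ large. On $\Omega$, if $x$ is $v$-quiet for all $v\ge w$, then $x$ is $v$-regular for all $v\ge w$.*

*Proof.* We use downward induction from $w_*$. It suffices to show that, for $w_0\le w<w_*$, a point that is $w$-quiet, $(w+1)$-regular and $w^2$-regular is $w$-regular.

We first claim that
$$|L_t'(z)|\le\frac{2w}{\operatorname{Im}z}\qquad\text{if }\ \max\{|t|,|z-x|\}\le\frac{w^{20}+w^{19}}n\ \text{ and }\ \operatorname{Im}z\ge\frac{w^{1.1}}n.\tag{4.3}$$
At heights at least $(w+1)^{1.1}/n$, this follows from $(w+1)$-regularity. The function $y\mapsto y\operatorname{Im}s_t(x'+iy)$ is increasing, so $\operatorname{Im}s_t\le C$ at the remaining heights. There, (2.6) gives $|L_t''|\le Cn/\operatorname{Im}z$. The remaining heights form an interval of length at most $Cw^{0.1}/n$, and (4.3) follows.

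Fix a net point $(t^*,z^*)$ and let $\eta=\operatorname{Im}z^*$, so that $\eta\le w^{20}/n\le n^{-4/5}$. Consider the characteristic $z_t=\phi_{t^*-t}(z^*)$ on $[t_w,t^*]$. Its height $y$ satisfies $y\asymp\eta+t^*-t$.

When $y\le w^{10}/n$, Lemma 4.1 applies with $v=2w$, by (4.3). When $y>w^{10}/n$, it applies with $v=w^2$, by $w^2$-regularity. In both cases,
$$v\sqrt{v/(ny)}\le Cw^{0.95}.$$
Differentiating (2.7) in $z$, we obtain
$$dL_t'(z_t)=dM_t+\Big(b'L_t'-\frac{L_t'L_t''}n+\Big(\frac12-\frac1\beta\Big)s_t''-\frac{Q_t'}2\Big)(z_t)\,dt .$$
The initial value satisfies $|L'_{t_w}(z_{t_w})|\le Cw^2n/w^{30}\le C/\eta$. The integrals of the absolute values of the four drift terms are at most
$$Cw^2\log w,\qquad Cw^{0.95}/\eta,\qquad C/\eta,\qquad\Lambda,$$
respectively. The first and last of these are at most $C/\eta$, because $w$ and $\Lambda$ are at most $w_*$.

Moreover, by (2.6),
$$\langle M\rangle=\frac2{\beta n}\int_{t_w}^{t^*}\sum_j\frac{dt}{|\lambda_j-z_t|^4}\le C\int_\eta^\infty\frac{dy}{y^3}\le\frac C{\eta^2}.$$
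Quietness therefore gives $\sup|M|\le w^{0.9}/\eta$. Thus $|L_t'(z_t)|\le Cw^{0.95}/\eta$ for all $t\in[t_w,t^*]$.

Given $(t,z)\in D(x,w)$, choose its net point. Then $|z-z_t|\le C/n$ and $\operatorname{Im}z\asymp\eta$. By (4.3) and (2.6), $|L_t''|\le Cn/\eta$ on the segment $[z,z_t]$. Hence $|L_t'(z)|\le Cw^{0.95}/\operatorname{Im}z$, which is at most $w/\operatorname{Im}z$ if $w_0$ is large. ∎

**Lemma 4.3.** *On $\Omega$, if $w\ge w_0$ and $x$ is $w^2$-regular, then the martingale in item 1 satisfies $\langle M\rangle\le Cw^{-14}$.*

*Proof.* Fix $t$ in layer $w$ such that no particle is at an endpoint of a block; this excludes only a null set of times. Put $z=\phi_{|t|}(x)$, $y=\operatorname{Im}z\asymp w^{20}/n$, and $h=w^{40}/(2n)$. By $w^2$-regularity, $\operatorname{Im}s_t(z)\le C$.

If $w^2\ge w_*$, call every block *near*. Otherwise, call a block near if it lies in $[x-h,x+h]$. Above a near block, at heights between $w^{2.2}/n$ and $w^{10}/n$, we have $|L_t'(z')|\le w^2/\operatorname{Im}z'$. This follows from (4.1) in the first case and from regularity in the second.

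The number $\pi|N_\Delta-n\mu(\Delta)|$ is the absolute difference between the values of $\operatorname{Im}L_t$ at the endpoints of $\Delta$. For a near block, use Lemma 2.1, with $\alpha=\pm i$, to raise both endpoints to height $w^{2.2}/n$. Then join them by a path that goes up to height $w^{10}/n$, across, and down. We obtain
$$|N_\Delta-n\mu(\Delta)|\le Cw^{2.2}+Cw^2\log w .$$

Since $n\mu(\Delta)\asymp w^{10}$, near blocks are nonempty. For $\lambda_j$ in a near block $\Delta$,
$$\Big|\frac1{\lambda_j-z}-\sqrt{\frac{n\mu(\Delta)}{N_\Delta}}\,\frac1{x_\Delta-z}\Big|\le\frac{Cw^{-7}}{|\lambda_j-z|}.$$
By (2.6), near blocks contribute at most $Cw^{-14}/y$ to the rate of quadratic variation.

Any other block is at distance at least $h/2$ from $x$. For these blocks we bound the particle part and the Gaussian part separately. By (2.6) and regularity, their total contribution is at most
$$C\big(\operatorname{Im}s_t(x+ih)+1\big)/h\le Cw^{-20}/y .$$
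The layer has length at most $w^{20}/n$, and the lemma follows. ∎

*Proof of Proposition 2.3(c).* By Lemma 4.2, $x$ is $v$-regular for every $v\ge w$. The martingale in item 3 has quadratic variation at most $C\log w$. Hence
$$|G_0(x)-G_t(x)|\le2w^{0.9}\le w\qquad\text{for }t\in[t_w,0],\tag{4.4}$$
which gives the first assertion.

We now integrate (2.7) along the path $z_t=z_t^w$ of item 4, for $t\in[-T,0]$. Its height $y$ satisfies $y\asymp|t|\vee\tau_w$, and $|z_t-x|\le Cy$. At time $t$, take $v=\max\{w,\lceil(ny)^{1/10}\rceil\}$. Then $v^{1.1}\le ny$ and $v^{20}\ge(ny)^2$. So $v$-regularity allows us to apply Lemma 4.1 at $z_t$. We obtain
$$\int_{-T}^0\frac{|L_t'(z_t)|^2}n\,dt\le\int_{-T}^0\frac{v^2}{ny^2}\,dt\le Cw,\qquad\int_{-T}^0|s_t'(z_t)|\,dt\le C+C\int_{-T}^0\sqrt{\frac v{ny}}\,\frac{dt}y\le C .$$
The term $Q_t$ contributes at most $\Lambda$. The term $bL_t'$ cancels for $t<-\tau_w$, and it contributes at most $Cw$ on $[-\tau_w,0]$. The initial value differs from $L_0(i)$ by at most $\Lambda$.

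It remains to treat the martingale. On $[-w^{20}/n,0]$ its quadratic variation is at most $C\int dt/y\le C\log w$. By item 4, its increment over this interval is at most $w^{0.9}$.

On $[-T,-w^{20}/n]$, its increment is the sum of three parts:

- the value of $M^{\rm out}(x)$ at time $-w^{20}/n$, which is at most $\Lambda$;
- the value of $G(x)$ at that time, which is within $w$ of $G_0(x)$ by (4.4);
- the martingales of item 1 for the layers $v>w$, which add up to at most $\sum_vv^{-2.1}\le C$ by Lemma 4.3 and quietness.

Therefore the point $z=z_0^w$ satisfies
$$|L(z)-L(i)-G_0(x)|\le C(w+\Lambda),$$
and (2.9) follows. Finally, $\operatorname{Im}z\asymp w^{1.1}/n$, and $|L'(z)|\le w/\operatorname{Im}z$ by $w$-regularity. Lemma 2.1 gives $F(x')\le F(z)+Cw^{1.1}$ whenever $|x'-x|\le1/n$. This proves (2.8). ∎
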